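\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{dfn}{Definition}[section]
\newtheorem{thm}[dfn]{Theorem}
\newtheorem{lem}[dfn]{Lemma}
\newtheorem{prop}[dfn]{Proposition}
\newtheorem{open}[dfn]{Open problem}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\T}{\mathbb T}
\newcommand{\Ba}{\mathbb B}
\newcommand{\fa}{\mathfrak a}
\newcommand{\cT}{\mathcal T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\epsilon}

\title[Time-respecting distance on random walk ranges]{Scaling limit of the time-respecting distance on random walk ranges in two and three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the time-respecting graph distance on the range of simple random walk in $\Z^2$ and $\Z^3$. This is the length of the shortest path that can be obtained from the walk by erasing loops. We prove that it has a scaling limit, which is a self-similar measurable function of the limiting Brownian motion. In particular, its fluctuations have the order of its mean and are not Gaussian. The growth exponent is strictly larger than $1/2$ even in the plane, where the exponent of the ordinary graph distance is conjectured to equal $1/2$. As a consequence, the least Hausdorff dimension of a loop-erasure of planar Brownian motion is a constant strictly larger than one.
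\end{abstract}

\maketitle

\section{Shortest paths on the random walk range}

Let $(S_n)_{n\ge0}$ be the simple random walk on $\Z^d$. Burdzy and Lawler \cite{BL} asked how the graph distance, the effective resistance and the number of cut points of its range grow with time. For $d\ge4$, much is now known. The distance between the endpoints is linear for $d\ge5$ \cite{Cr}, and its mean is asymptotic to $cn(\log n)^{-1/2}$ for $d=4$ \cite{SW}. Adhikari and Okada \cite{AO} estimated its variance and proved that the fluctuations are Gaussian for $d\ge6$. Together with Shiraishi \cite{AOS}, they found stable fluctuations for $d=4,5$.

In dimensions two and three, the walk makes loops at every scale, and a shortest path has to choose among them. B\"aumler and Hutchcroft \cite{BH} proved that a distance exponent exists for a discretization of the Brownian trace. Shiraishi \cite{Sh26} proved this independently for $d=3$ and also constructed subsequential limits. Both papers leave the random walk open. In the plane, the graph distance is conjectured to be $n^{1/2+o(1)}$; see \cite{BH,ZDH}. Its continuum counterpart is the question of whether the planar Brownian trace contains curves of dimension arbitrarily close to one (see the open problems in \cite{MP}).

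In this paper, we consider paths that use the steps of the walk in chronological order. Following a suggestion of Gwynne, a time-respecting shortest path exponent was recently studied numerically for $d=3$ in \cite{SLD}. We determine the scaling behavior of the time-respecting distance for both $d=2$ and $d=3$. To our knowledge, this is the first convergence theorem for a shortest path problem on the planar range.

We now give the definitions. For integers $0\le s\le t$, let
\[
X[s,t]:=\min\Big\{\sum_{i=1}^N(v_i-u_i)\Big\},\qquad X_n:=X[0,n].
\]
The minimum is over all $N$ and all integers $s=u_1\le v_1\le u_2\le\dots\le v_N=t$ such that $S_{v_i}=S_{u_{i+1}}$ for $i<N$. Thus $X_n$ is the least length that can be reached by erasing loops from $S[0,n]$ in any order. It lies between the graph distance of \cite{AO} and the length of the loop-erased walk.

Let $\T:=\{(s,t):0\le s\le t\}$, and let $B$ be a standard Brownian motion in $\mathbb R^d$. We write $\Ba(x,r)$ for a closed Euclidean ball and $B^1$ for the first coordinate of $B$. We omit integer parts. The letters $c,C$ denote positive constants that may change from line to line. From now on, $d\in\{2,3\}$.

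\begin{prop}\label{prop:main}
There are constants $\theta=\theta_d$ and $\alpha_d>0$ such that $\E X_n$ is regularly varying with index $\theta$ and
\[
\mathrm{Var}(X_n)\sim\alpha_d(\E X_n)^2 .
\]
Moreover, $1/2<\theta_2\le5/8$ and $1/2<\theta_3\le5/6$.
\end{prop}

\begin{thm}\label{thm:main}
There is a lower semicontinuous function $D:\T\to[0,\infty)$, which is a measurable function of $B$, such that, as $n\to\infty$,
\[
\Big(\big(\sqrt{d/n}\,S_{nt}\big)_{t\ge0},\ \Big(\frac{X[ns,nt]}{\E X_n}\Big)_{(s,t)\in\T}\Big)\stackrel{d}{\to}(B,D).
\]
The first coordinate converges locally uniformly. The second converges in finite-dimensional distributions and in the sense of epigraphs. The limit has the following properties.
\begin{enumerate}
\item Almost surely, $D(s,t)=0$ if and only if $B_s=B_t$.
\item Almost surely, for all $s\le q\le t$,
\begin{equation}\label{glue}
D(s,t)=\min\{D(s,v)+D(u,t): s\le v\le q\le u\le t,\ B_v=B_u\}.
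\end{equation}
\item Replacing $B$ by $\lambda^{-1/2}B_{\lambda\,\cdot}$ replaces $D$ by $\lambda^{-\theta}D(\lambda\,\cdot,\lambda\,\cdot)$. Rotating $B$ leaves $D$ unchanged.
\end{enumerate}
In particular, $(X_n-\E X_n)/\sqrt{\mathrm{Var}(X_n)}$ converges in distribution to a non-Gaussian random variable of variance one.
\end{thm}

Call a compact set $Z\subset[0,1]$ \emph{chronological} if $B_v=B_u$ for every bounded component $(v,u)$ of $\mathbb R\setminus Z$. The set $B(Z)$ is then a curve obtained from $B$ by erasing loops. Zhan's loop-erasure \cite{Zh} is of this form.

\begin{thm}\label{thm:dim}
Almost surely, every chronological set $Z$ such that $B(Z)$ has more than one point satisfies $\dim_HB(Z)\ge2\theta$. Equality holds for some chronological set containing $0$ and $1$. In particular, no loop-erasure of planar Brownian motion is rectifiable.
\end{thm}

\begin{open}
We do not prove a limit theorem for the ordinary graph distance, and the conjecture that its planar exponent is $1/2$ remains open. If the conjecture is true, then Proposition \ref{prop:main} shows that it is shorter than $X_n$ by a power of $n$. Is the planar limit $D$ conformally covariant? Is $\E X_n$ asymptotic to a pure power?
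\end{open}

The main difficulty in the proof is that a shortest path may use exceptional parts of the walk, and so avoid any local structure that merely has positive probability. Proposition \ref{prop:barrier} rules this out. We grow the set of points that can be reached cheaply. Each time this set advances, its capacity increases by at most the \emph{square} of an escape probability. With probability proportional to the \emph{first} power, the walk builds an expensive barrier behind itself and never returns. Only a few such escapes are possible, so the capacity hardly grows. We use this estimate three times: for tightness, for uniqueness, and for $\theta>1/2$.

Several ingredients come from earlier work. The relation between capacity and squared escape probabilities underlies Lawler's two-walk estimates \cite{La91}. Ding and Wirth \cite{DW} follow the capacity of a growing chemical ball for the Gaussian free field. The tail bound \eqref{tail} is the argument of \cite{BH}. Uniqueness through optimal bi-Lipschitz constants is due to Gwynne and Miller \cite{GM}, and was adapted to long-range percolation in \cite{DFH}. We also use the bridge decomposition of \cite{HW} and a greedy lattice animal bound in the spirit of \cite{CGGK}.

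\section{Preparations in $d=2,3$}

In this section, we prove upper bounds and construct subsequential limits.

\subsection{Upper bounds}

A minimizing sequence of intervals either covers a given time $q$ or jumps over it. Hence, for integers $s\le q\le t$,
\begin{equation}\label{dglue}
X[s,t]=\min\{X[s,v]+X[u,t]:s\le v\le q\le u\le t,\ S_v=S_u\}.
\end{equation}
In particular, the triangle inequality holds for increasing times. Put
\[
\Gamma_n:=\max_{t\le n}X[0,t],\qquad a_n:=\E\Gamma_n .
\]
The sequence $a_n$ is nondecreasing and subadditive, and $a_n\ge\max(1,c\sqrt n)$. We use the norm $\|Y\|_\psi:=\inf\{\lambda>0:\E e^{|Y|/\lambda}\le2\}$. Recall that $\|\max_{i\le N}Y_i\|_\psi\le C\log(N+1)\max_i\|Y_i\|_\psi$.

The process $X[0,t]$ increases by at most one in a step. Applying the Markov property when it first reaches an integer $x$ gives $\Pb(\Gamma_n\ge x+y)\le\Pb(\Gamma_n\ge x)\Pb(\Gamma_n\ge y)$. Taking multiples of $\lceil2a_n\rceil$, we obtain
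\begin{equation}\label{tail}
\|\Gamma_n\|_\psi\le Ca_n .
\end{equation}

Fix $\kappa:=1/5$. We call $n$ \emph{$A$-regular} if $a_m\le A(m/n)^\kappa a_n$ for all $m\le n$. Since $a_n/n^\kappa\to\infty$, there are infinitely many $1$-regular integers. Define
\[
\omega_n(\delta,T):=a_n^{-1}\max\{X[s,t]:0\le s\le t\le Tn,\ t-s\le\delta n\}.
\]

\begin{lem}\label{lem:mod}
If $n$ is $A$-regular and $0<\delta\le\min(T,2)$, then
\[
\|\omega_n(\delta,T)\|_\psi\le CA\delta^\kappa\log(2T/\delta).
\]
\end{lem}

\begin{proof}
An integer interval of length at most $\delta n$ is a union of intervals $[i2^j,(i+1)2^j]$ with $2^j\le\delta n$, using at most two for each $j$. For each $j$, there are at most $Tn2^{-j}$ such intervals in $[0,Tn]$. By \eqref{tail}, the norm is at most $CA\sum_{2^j\le\delta n}(2^j/n)^\kappa\log(2Tn2^{-j})$.
\end{proof}

\subsection{A hitting estimate}

The next lemma turns near-intersections into intersections. Estimates of this kind go back to Lawler \cite{La96}.

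\begin{lem}\label{lem:hit}
Fix $\delta,T,\eps>0$, and let $S'$ be an independent walk. Let $\mathsf H_{n,\eta}$ be the event that, for all $u\in[\delta n,Tn]$ and all $z\in\Z^d$ with $|z-S_u|\le\eta\sqrt n$,
\[
\Pb^z\big(S'[0,\delta n]\cap S[u-\delta n,u]\ne\emptyset\mid S\big)\ge1-\eps .
\]
Then $\lim_{\eta\to0}\liminf_{n\to\infty}\Pb(\mathsf H_{n,\eta})=1$.
\end{lem}

\begin{proof}
Put $L:=\lfloor\log_4\eta^{-1/2}\rfloor$ and $\rho_i:=2\cdot4^i\eta\sqrt n$. Let $K_i$ be the part of $S$ between its exits from $\Ba(0,\rho_i)$ and $\Ba(0,2\rho_i)$. For $\rho=\rho_i$ and $x,y\in\Ba(0,2\rho+1)$, the Green function of $\Ba(0,4\rho)$ satisfies
\[
c\rho^{2-d}\le G(x,y)\le C\rho^{3-d}(1+|x-y|)^{-1}.
\]

Fix $p>0$. If $c_p$ is small, then $K_i$ has at least $k=c_p\rho^2$ steps with conditional probability at least $1-p/2$, given the past. Also, $\E\sum_{j,j'\le k}(1+|S_j-S_{j'}|)^{-1}\le Ck^{3/2}$. Apply Markov's inequality to the energy of the occupation measure of these $k$ steps. With conditional probability at least $1-p$, the capacity of $K_i$ in $\Ba(0,4\rho)$ is then at least $c_p'\rho^{d-2}$. In that case, $S'$ hits $K_i$ between its exits from $\Ba(0,\rho_i)$ and $\Ba(0,\rho_{i+1})$ with conditional probability at least some $\gamma(p)>0$.

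The probability that fewer than half of the indices $i<L$ have this property is at most $2^Lp^{L/2}$. For a small fixed $p$, this is at most $\eta^5$ for all small $\eta$. Each walk leaves $\Ba(0,\rho_L)$ before time $\delta n/2$, except with probability $Ce^{-c\delta/\eta}$. Hence, for small $\eta$ and large $n$, with probability at least $1-\eta^4$,
\[
\min_{|z|\le2\eta\sqrt n}\Pb^z\big(S'[0,\delta n]\cap S[0,\delta n/2]\neq\emptyset\mid S\big)\ge1-\eps .
\]
Apply this to the walk run backwards from each multiple of $\eta^3n$ in $[\delta n/2,Tn]$. The total failure probability is $O(\eta)$. Moreover, with probability $1-O(\eta^{-3}e^{-c/\eta})$, the walk moves by at most $\eta\sqrt n$ between consecutive multiples. This proves the lemma.
\end{proof}

\subsection{Subsequential limits}

Let $B_n(t):=\sqrt{d/n}\,S_{nt}$, interpolated linearly. Set $D_n(s,t):=X[ns,nt]/a_n$ if $ns,nt\in\Z$, and $D_n(s,t):=\infty$ otherwise. We use the normalization $a_n$ until the end of Section \ref{sec:unique}.

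For lower semicontinuous functions $\T\to[0,\infty]$, convergence of epigraphs $f_n\to f$ means the following. For every $z_n\to z$ we have $\liminf f_n(z_n)\ge f(z)$, and for some $z_n\to z$ we have $f_n(z_n)\to f(z)$. This topology is compact and metrizable \cite[Chapter 7]{RW}. An \emph{$A$-regular limit} is a limit in distribution $(B,D)$ of $(B_n,D_n)$ along a sequence of $A$-regular integers. Put
\[
\omega(\delta,T):=\sup\{D(s,t):t\le T,\ t-s\le\delta\},\qquad \fa(\lambda):=\E\sup_{t\le\lambda}D(0,t).
\]

A \emph{system} consists of $B$ and finitely many finite, lower semicontinuous random functions on $\T$, with independent stationary increments. Here the data in a time interval are the increments of $B$ and the values of the functions at pairs of times in that interval. We require that the data in intervals with disjoint interiors be independent, and that their law be invariant under time shifts. All $\sigma$-fields are completed.

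\begin{prop}\label{prop:limit}
Every $A$-regular limit has the following properties.
\begin{enumerate}
\item[(a)] $\|\omega(\delta,T)\|_\psi\le CA\delta^\kappa\log(2T/\delta)$ for $\delta\le\min(T,1)$.
\item[(b)] Almost surely, \eqref{glue} holds for all $s\le q\le t$.
\item[(c)] If $\sigma\le s\le\sigma+\delta\le t\le T$ and $B[\sigma,s]\cap B[\sigma+\delta,t]=\emptyset$, then $|D(s,t)-D(\sigma,t)|\le\omega(\delta,T)$. The symmetric statement holds at the right endpoint.
\item[(d)] $(B,D)$ is a system.
\item[(e)] Along the same sequence, $X[ns,nt]/a_n$ converges jointly to $D(s,t)$ at fixed pairs of times, and $a_{\lambda n}/a_n\to\fa(\lambda)$. In particular, $\fa(1)=1$.
\end{enumerate}
\end{prop}

\begin{proof}
Pass to a subsequence and use Skorokhod's representation. We may assume that $(B_n,D_n)\to(B,D)$ almost surely, and that $\omega_n(\delta,T)\to\bar\omega(\delta,T)$ for rational parameters. By Lemma \ref{lem:mod}, $\bar\omega(\delta,T)\to0$ as $\delta\to0$. That lemma and Fatou's lemma also give (a) and show that $D$ is finite.

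For (b), take $(s_n,t_n)\to(s,t)$ with $D_n(s_n,t_n)\to D(s,t)$. Apply \eqref{dglue} at a time converging to $q$, and extract a convergent subsequence of minimizers. This gives $v\le q\le u$ such that
\begin{equation}\label{split0}
B_v=B_u,\qquad D(s,t)\ge D(s,v)+D(u,t).
\end{equation}
It remains to prove that
\begin{equation}\label{jump}
D(s,t)\le D(s,v)+D(u,t)\quad\text{whenever }s\le v\le u\le t\text{ and }B_v=B_u .
\end{equation}

Fix positive rationals $q,\delta,x,y,T$ and closed rational intervals $I,J\subset[0,T]$. Let $\mathsf N_{n,\eta}$ be the event that
\[
\min_{I\times J}D_n>x+y+2\omega_n(\delta,T),
\]
although there are $s\in I$, $t\in J$, $v\le q-3\delta$ and $u\ge q+3\delta$ with
\[
D_n(s,v)\le x,\qquad D_n(u,t)\le y,\qquad|B_n(v)-B_n(u)|\le\eta .
\]
Let $U$ be the set of $u\ge q+3\delta$ such that $D_n(u,t)\le y$ for some $t\in J$. Let $v^*$ be the first time at which $B_n(v^*)$ is within $\eta$ of $B_n(U)$ and $D_n(s,v^*)\le x$ for some $s\in I$. On $\mathsf N_{n,\eta}$, we have $v^*\le q-3\delta$. By \eqref{dglue}, the walk on $[v^*,v^*+\delta]$ then misses its own pieces on $[u-\delta,u]$ for all $u\in U$.

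Condition on the increments after time $qn$, and suppose that they satisfy the event of Lemma \ref{lem:hit}. If these increments are attached at a fixed point $z$ instead of $S_{qn}$, then $v^*$ is a stopping time. The probability of missing is then at most $\eps$, and this event depends only on $S[0,(q-\delta)n]$. Given that part of the walk, $\Pb(S_{qn}=z)\le C(\delta n)^{-d/2}$. Summing over $|z|\le\Lambda\sqrt n$ gives
\[
\Pb(\mathsf N_{n,\eta})\le C\Lambda^d\delta^{-d/2}\eps+\Pb(|S_{qn}|>\Lambda\sqrt n)+\Pb(\mathsf H_{n,\eta}^c).
\]
Thus $\lim_{\eta\to0}\limsup_n\Pb(\mathsf N_{n,\eta})=0$.

Suppose that \eqref{jump} fails with $v<u$. By lower semicontinuity, we can choose the rational parameters so that, for every $\eta$, the event $\mathsf N_{n,\eta}$ holds for all large $n$. By Fatou's lemma, this has probability zero.

Now let $v=u=w$. We may assume that $s<w<t$. Apply \eqref{split0} to $(s,w)$ at $w-\delta$ and to $(w,t)$ at $w+\delta$. We obtain $v_\delta<w<u_\delta$ with $D(s,v_\delta)\le D(s,w)$ and $D(u_\delta,t)\le D(w,t)$. Both $B_{v_\delta}$ and $B_{u_\delta}$ tend to $B_w$. Along a sequence $\delta\to0$, these times converge to $v'\le u'$. If $v'<u'$, use lower semicontinuity and the previous case. If $v'=u'$, concatenate the approximating discrete paths through $[v_\delta,u_\delta]$. The additional cost is bounded by $\bar\omega$ and tends to zero. This proves (b).

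For (c), the triangle inequality gives $D(\sigma,t)\le D(s,t)+\omega(\delta,T)$. Conversely, apply \eqref{split0} to $(\sigma,t)$ at $s$. The resulting time $u$ is less than $\sigma+\delta$, so
\[
D(s,t)\le D(s,u)+D(u,t)\le\omega(\delta,T)+D(\sigma,t).
\]

A fixed time is almost surely not a double time of $B$. By (c), the restriction of $D$ to a compact interval is therefore determined by its restriction to the interior. Hence (d) follows from the same properties of the walk.

Finally, suppose that $s<s'<t'<t$, with $s'-s$ and $t-t'$ less than $\delta$. For $T>t$,
\[
D(s,t)\le\liminf_n\frac{X[ns,nt]}{a_n}\le\limsup_n\frac{X[ns,nt]}{a_n}\le D(s',t')+2\bar\omega(\delta,T).
\]
By (c), this gives convergence at fixed times. The maxima defining $a_{\lambda n}$ and $\fa(\lambda)$ differ from maxima over a grid of mesh $\delta$ by at most the corresponding moduli. Uniform integrability now gives (e).
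\end{proof}

\section{Lower bounds for the distance}

\subsection{Barriers}

We state the main estimate in a form that also applies to differences of distances. A \emph{cost} is a nonnegative linear combination $\Delta$ of the functions of a system, with coefficients of either sign, that has the following property. Almost surely, for all $s\le q\le t$, there are $s\le v\le q\le u\le t$ with
\[
B_v=B_u,\qquad\Delta(s,t)\ge\Delta(s,v)+\Delta(u,t).
\]
We call this \emph{splitting} $(s,t)$ at $q$. Every $A$-regular limit $D$ is a cost.

\begin{dfn}
Let $0<\eps\le1$ and $m>0$. The interval $[0,\ell]$ is an \emph{$(\eps,m)$-barrier} for $\Delta$ if
\begin{enumerate}
\item[(i)] $\sup_{t\le\ell}|B_t|\le\sqrt\ell/\eps$ and $B^1_\ell\ge3\eps\sqrt\ell$;
\item[(ii)] $\Delta(s,t)\ge m$ whenever $0\le s\le t\le\ell$, $B^1_s\le\eps\sqrt\ell$ and $B^1_t\ge B^1_\ell-\eps\sqrt\ell$.
\end{enumerate}
For other intervals, we use the increments of $B$.
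\end{dfn}

\begin{prop}\label{prop:barrier}
Suppose that $[0,\ell]$ is an $(\eps,m)$-barrier for a cost $\Delta$ with probability at least $p>0$. For $T,M,\eta,\Lambda>0$, consider the event that $\sup_{t\le T}|B_t|\le\Lambda\sqrt T$ and that there are $s\le t\le T$ with
\[
|B_t-B_s|\ge\eta\sqrt T,\qquad\Delta(s,t)<M .
\]
Its probability is at most $Cp^{-1}(1+M/m)(\ell/T)^{1/4}$, where $C=C(\eps,\eta,\Lambda)$.
\end{prop}

\begin{proof}
Put $R:=\eta\sqrt T/4$ and $r:=10\sqrt\ell/\eps$. We may assume that $R\ge1000r$, since otherwise the bound is trivial. Cover $\Ba(0,\Lambda\sqrt T)$ by $C$ balls $\Ba(z,R)$ with $|z|\le\Lambda\sqrt T$, and fix one of them. Let $O$ be the open ball with center $z$ and radius $2\Lambda\sqrt T+4R$, and let $\tau$ be its exit time. Define
\[
\cL(t):=\inf\{\Delta(s,t):s\le t,\ B_s\in\Ba(z,R)\}.
\]
It suffices to bound the probability of
\[
\mathsf E:=\{\text{there is }t<\tau\text{ with }\cL(t)<M\text{ and }|B_t-z|\ge3R\}.
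\]

\textit{Part 1: The exploration.}
Start with $V_0:=\Ba(z,R+r)$, and set
\[
\tau_j:=\inf\{t:\cL(t)<M,\ B_t\notin V_{j-1}\},\qquad x_j:=B_{\tau_j},\qquad V_j:=V_{j-1}\cup\Ba(x_j,r).
\]
We perform step $j$ as long as $\tau_j<\tau$ and $V_{j-1}\subset\Ba(z,2R)$. Let $J$ be the number of steps. By the d\'ebut theorem, the $\tau_j$ are stopping times for the right-continuous filtration $(\mathcal F_t)$ of the system.

We claim that $x_j\in\partial V_{j-1}$. It is not an interior point, by definition. For small $\delta$, choose $t\in[\tau_j,\tau_j+\delta]$ with $\cL(t)<M$ and $B_t\notin V_{j-1}$. Choose $s$ with $B_s\in\Ba(z,R)$ and $\Delta(s,t)<M$. Since $|B_s-B_t|\ge r$, we have $s<\tau_j-\delta$. Splitting at $\tau_j-\delta$ gives $v<\tau_j$ with $\cL(v)<M$ and $B_v\in B[\tau_j-\delta,\tau_j+\delta]$. Then $B_v\in V_{j-1}$, and the claim follows as $\delta\to0$.

Thus the sets $V_j$ are connected, the points $x_j$ are at mutual distance at least $r$, and $J$ is finite. On $\mathsf E$, the set $V_J$ is not contained in $\Ba(z,2R)$.

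\textit{Part 2: The growth of the capacity.}
Let $U_j$ be the closed $10r$-neighborhood of $V_j$. Let $g_j(x)$ be the probability that Brownian motion from $x$ leaves $O$ before hitting $U_j$. Write $\cE(f):=\int_O|\nabla f|^2$, so that $\cE(g_j)$ is the capacity of $U_j$ in $O$. Put
\[
K_j:=\Ba(x_j,35r),\qquad G_j:=\max_{K_j}g_{j-1}.
\]
Take a cutoff $\chi$ that equals one on $\Ba(x_j,11r)$, vanishes outside $\Ba(x_j,20r)$, and satisfies $|\nabla\chi|\le1/r$. The function $g_{j-1}$ is orthogonal to $\chi g_{j-1}$ and $\chi^2g_{j-1}$ for the Dirichlet form. The Dirichlet principle therefore gives
\begin{equation}\label{capinc}
\cE(g_j)-\cE(g_{j-1})\le\cE\big((1-\chi)g_{j-1}\big)-\cE(g_{j-1})=\int g_{j-1}^2|\nabla\chi|^2\le Cr^{d-2}G_j^2 .
\end{equation}
For $d=3$, we use $G_j\le1$. For $d=2$, the set $U_{j-1}$ is connected, contains $x_j$, and extends to distance $R$ from $x_j$. The Beurling estimate \cite[Section 3.8]{La05} then gives $G_j\le C(r/R)^{1/2}$.

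We next bound the total increase on $\mathsf E$. We have $\cE(g_J)-\cE(g_0)=\cE(g_0-g_J)$. The function $g_0-g_J$ vanishes on $\partial O$ and is at least $c$ on $U_J\setminus\Ba(z,3R/2)$. This set contains balls of radius $r$ whose centers are at distances $3R/2+3ir$ from $z$, for $1\le i\le R/(6r)$. The uniform probability measure on their union has Green energy at most $C$ for $d=2$, and at most $CR^{-1}\log(R/r)$ for $d=3$. Hence, on $\mathsf E$,
\begin{equation}\label{captot}
\cE(g_J)-\cE(g_0)\ge
\begin{cases}
c&\text{for }d=2,\\
cR/\log(R/r)&\text{for }d=3.
\end{cases}
\end{equation}

\textit{Part 3: An escape behind a barrier.}
Fix a step $j$ with $G_j>0$. Let $g^*$ be the probability of leaving $O$ before hitting $U_{j-1}\cup K_j$, and let $\Sigma:=\partial\Ba(x_j,40r)$. From any point of $K_j$, Brownian motion hits $\Ba(x_j,10r)\subset U_{j-1}$ before $\Sigma$ with probability at least $c$. Thus
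\[
G_j\le(1-c)\max_\Sigma g_{j-1}\le(1-c)\Big(\max_\Sigma g^*+G_j\Big).
\]
So there is $y\in\Sigma$ with $g^*(y)\ge cG_j$. In particular, $y\notin U_{j-1}$, and $\Ba(y,10r)$ is disjoint from $V_{j-1}$.

Let $\nu:=(y-x_j)/(40r)$ and $w:=x_j+33r\nu$. Choose unit vectors $\nu(\rho)$ that equal $e_1$ for $\rho\le r/2$, equal $\nu$ for $\rho\ge r$, and turn at speed at most $2\pi/r$ in between. The curve
\[
\gamma(\rho):=w+\rho\,\nu(|\rho|),\qquad-33r\le\rho\le7r,
\]
joins $x_j$ to $y$. The sets $\gamma[-33r,0]$ and $\gamma[r/4,7r]$ are at distance at least $r/4$. Indeed, if two radii differ by less than $r/4$, then the corresponding unit vectors make an angle of at most $\pi/2$.

Let $\tau'$ be the first multiple of $\ell$ that is at least $\tau_j+\ell$. Put $\tau'':=\tau'+\ell$ and $\delta_0:=\eps\sqrt\ell/2\le r/20$. We call step $j$ \emph{successful} if the following four events occur.
\begin{enumerate}
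\item During $[\tau_j,\tau']$, $B$ stays within $\delta_0$ of $\gamma[-33r,0]$, and $|B_{\tau'}-w|\le\delta_0$.
\item The interval $[\tau',\tau'']$ is an $(\eps,m)$-barrier.
\item During $[\tau'',\tau''+\ell]$, $B$ stays within $\delta_0$ of the segment from $B_{\tau''}$ to $\gamma(r/4)$ followed by $\gamma[r/4,7r]$. It ends within $\delta_0$ of $y$.
\item During $[\tau''+\ell,\tau]$, $B$ avoids $V_{j-1}\cup K_j$.
\end{enumerate}
The routes in (1) and (3) have length at most $C\sqrt\ell/\eps$. By the Cameron--Martin formula, each of these events has conditional probability at least $c$. Since $\tau'$ takes countably many values, (2) has conditional probability at least $p$. The probability of (4), as a function of the starting point, is harmonic in the interior of $\Ba(y,5r)$ and dominates $g^*$. Harnack's inequality gives
\begin{equation}\label{success}
\Pb(j\text{ is successful}\mid\mathcal F_{\tau_j})\ge cpG_j\qquad\text{on }\{j\le J\}.
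\end{equation}

On a successful step, the barrier lies in $N:=\Ba(B_{\tau'},r/10)\subset\Ba(w,0.15r)$, and $B[\tau_j,\tau'']\subset K_j$. The construction also gives the following facts.
\begin{itemize}
\item $B[\tau',\tau]$ avoids $V_{j-1}$, and $B[\tau'',\tau]$ avoids $B[\tau_j,\tau']$.
\item Points of $B[\tau_j,\tau']\cap N$ have first coordinate at most $B^1_{\tau'}+\eps\sqrt\ell$.
\item Points of $B[\tau'',\tau]\cap N$ have first coordinate at least $B^1_{\tau''}-\eps\sqrt\ell$.
\end{itemize}
To check these, note that the first coordinate increases along the segment in (3), and that $B^1_{\tau''}\ge B^1_{\tau'}+3\eps\sqrt\ell$. The rest of the route in (3) stays away from $N$ and from the route in (1). The whole route stays in $\Ba(y,9r)$.

\textit{Part 4: Counting the escapes.}
Put $\mu_j:=\inf_{\tau_j\le t<\tau}\cL(t)$. This is nondecreasing in $j$, and $0\le\mu_j<M$ for $j\le J$.

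Suppose that $j$ is successful. Let $\tau''\le t<\tau$, $B_s\in\Ba(z,R)$ and $\Delta(s,t)<M$. Then $s<\tau'$. Split $(s,t)$ at $\tau'$ to obtain $v\le\tau'\le u$. Since $\cL(v)<M$ and $B_v=B_u\notin V_{j-1}$, we have $v\ge\tau_j$. It follows that $u\le\tau''$ and $B^1_u\le B^1_{\tau'}+\eps\sqrt\ell$. Now split $(u,t)$ at $\tau''$ to obtain $v'\le\tau''\le u'$. The point $B_{v'}=B_{u'}$ lies in $N$, so its first coordinate is at least $B^1_{\tau''}-\eps\sqrt\ell$. The barrier gives $\Delta(u,v')\ge m$, and therefore
\[
\Delta(s,t)\ge\Delta(s,v)+\Delta(u,v')\ge\mu_j+m .
\]
Hence $\mu_i\ge\mu_j+m$ for every step $i$ with $\tau_i\ge\tau''$.

At most $C$ steps occur during $[\tau_j,\tau'']$, because their positions are $r$-separated points of $K_j$. Thus there are at most $C(1+M/m)$ successful steps. By \eqref{success},
\[
\E\sum_{j\le J}G_j\le Cp^{-1}(1+M/m).
\]
Combine this with \eqref{capinc}, \eqref{captot} and Markov's inequality. In both dimensions, we obtain $\Pb(\mathsf E)\le Cp^{-1}(1+M/m)(r/R)^{1/2}$.
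\end{proof}

\subsection{Existence of barriers}

An interval $[\sigma,\sigma']$ with $\sigma<\sigma'$ is a \emph{bridge} if, within this interval, $B^1$ attains its minimum only at $\sigma$ and its maximum only at $\sigma'$.

\begin{lem}\label{lem:bridge}
Let $\sigma,\sigma'\in[0,1]$ be measurable functions of $B$, and let $\mathsf A$ be the event that $[\sigma,\sigma']$ is a bridge. For $\delta,\pi>0$, there are $\eps,p>0$, depending only on $\sigma,\sigma',\delta,\pi$, with the following property. Let $\Delta$ be a cost and $m>0$. Suppose that, with probability at least $\pi$, the event $\mathsf A$ holds and
\[
\Delta(s,t)\ge m\quad\text{for all }s\le t\text{ with }s\in[\sigma,\sigma+\delta],\ t\in[\sigma'-\delta,\sigma'] .
\]
Then, for some deterministic $\ell\le1$, the interval $[0,\ell]$ is an $(\eps,m)$-barrier with probability at least $p$.
\end{lem}

\begin{proof}
On $\mathsf A$, take a rational interval $[q,q']\subset[\sigma,\sigma']$ with endpoints sufficiently close to $\sigma$ and $\sigma'$. For all small $\eps$, it satisfies (i), and every pair in (ii) has $s\le\sigma+\delta$ and $t\ge\sigma'-\delta$. These conditions concern only $B$. Enumerate the rational intervals. For large $N$, outside an event of probability $\pi/2$, one of the first $N$ intervals works on $\mathsf A$ with $\eps=1/N$. One of them is thus a barrier with probability at least $\pi/(2N)$. Now use stationarity.
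\end{proof}

\begin{lem}\label{lem:exists}
There are $\eps,p>0$, depending only on $A$, such that the following holds for every $A$-regular limit. For some $\ell\le1$, the interval $[0,\ell]$ is an $(\eps,\eps)$-barrier for $D$ with probability at least $p$.
\end{lem}

\begin{proof}
All constants in this proof depend only on $A$. The variable $\sup_{t\le1}D(0,t)$ has mean one and bounded second moment. It therefore exceeds $1/2$ with probability at least $c$. By Proposition \ref{prop:limit}(a), there is $q$ in a fixed finite subset of $(0,1]$ such that $\Pb(D(0,q)\ge1/4)\ge c$.

Let $\sigma_0$ be the time of the maximum of $B^1$ on $[0,q]$. Let $\sigma_1$ be the time of its minimum on $[\sigma_0,q]$, let $\sigma_2$ be the time of its maximum on $[\sigma_1,q]$, and continue in this way. Define $\sigma_{-1},\sigma_{-2},\dots$ similarly, going backwards. Almost surely, each $[\sigma_i,\sigma_{i+1}]$ is a bridge for $B$ or for $-B$. Also, $\sigma_i\to q$ and $\sigma_{-i}\to0$, since $B^1$ is not constant on any interval. We have
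\[
D(0,q)\le D(0,\sigma_{-K})+\sum_{-K\le i<K}D(\sigma_i,\sigma_{i+1})+D(\sigma_K,q).
\]
By (a), we can fix $K$ so that the two outer terms sum to more than $1/8$ with probability at most $c/2$. Hence $\Pb(D(\sigma_i,\sigma_{i+1})\ge c')\ge c'$ for some $-K\le i<K$. Since $(-B,D)$ and $(B,D)$ have the same law, we may assume that this interval is a bridge for $B$.

Moving both endpoints inward by at most $\delta$ decreases $D$ by at most $2\omega(\delta,1)$. For a small fixed $\delta$, we can thus apply Lemma \ref{lem:bridge}. Only finitely many pairs $(q,i)$ are involved, so the constants are uniform.
\end{proof}

\subsection{Estimates at all scales}

\begin{lem}\label{lem:regular}
There is $A<\infty$ such that every $n$ is $A$-regular.
\end{lem}

\begin{proof}
Let $(B,D)$ be a $1$-regular limit. The event $\{|B_T|\ge\sqrt T,\ \sup_{t\le T}|B_t|\le2\sqrt T\}$ has a positive probability that does not depend on $T$. Apply Lemma \ref{lem:exists} and Proposition \ref{prop:barrier} with $M=cT^{1/4}$, where $c$ is small. For large $T$, we obtain $\fa(T)\ge c'T^{1/4}$, uniformly over these limits.

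Fix an integer $T$ with $c'T^{1/4}>T^\kappa$. By compactness and Proposition \ref{prop:limit}(e), $a_{Tn}>T^\kappa a_n$ for every large $1$-regular $n$. Hence there is another $1$-regular integer in $(n,Tn]$. It follows that every large $n$ has a $1$-regular integer $n'$ in $[n,Tn]$. For $m\le n$, subadditivity gives $a_m\le(m/n')^\kappa a_{n'}\le T(m/n)^\kappa a_n$.
\end{proof}

From now on, a \emph{limit} means any subsequential limit of $(B_n,D_n)$. Put $\fa_k:=\fa(2^{-k})$ and $\Phi(I):=\sup\{D(s,t):s\le t\text{ in }I\}$. A dyadic interval has \emph{level} $k$ if its length is $2^{-k}$. If $(B,D)$ is a limit along $n_i$, then
\begin{equation}\label{rescale}
\big(2^{k/2}B_{2^{-k}\cdot},\ \fa_k^{-1}D(2^{-k}\cdot,2^{-k}\cdot)\big)
\end{equation}
is a limit along $2^{-k}n_i$. Subadditivity and Lemma \ref{lem:regular} give
\begin{equation}\label{ratio}
2^{-j}\le\fa_{k+j}/\fa_k\le A2^{-\kappa j}.
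\end{equation}

\begin{lem}\label{lem:uniform}
The following estimates hold uniformly over all limits and all intervals $I$ of level $k\ge0$.
\begin{enumerate}
\item[(a)] $\|\Phi(I)\|_\psi\le C\fa_k$, and $\E e^{\lambda\Phi(I)/\fa_k}\le C(\lambda)$ for every $\lambda$.
\item[(b)] For $\eta,\pi>0$, there is $\eta'>0$ such that, with probability at least $1-\pi$, we have $D(s,t)\ge\eta'\fa_k$ for all $s\le t$ in $I$ with $|B_t-B_s|\ge\eta2^{-k/2}$.
\end{enumerate}
\end{lem}

\begin{proof}
The first bound in (a) is Proposition \ref{prop:limit}(a), applied to \eqref{rescale}. The variable $\Phi(I)$ is at most the sum of $\Phi(J)$ over the $2^j$ subintervals of level $k+j$. These variables are independent. By \eqref{ratio}, each satisfies $\E e^{\lambda\Phi(J)/\fa_k}\le2$ once $j=j(\lambda)$ is large. This gives the second bound.

For (b), apply Lemma \ref{lem:exists} to the rescaling at level $k+j$. We obtain a barrier of length at most $2^{-k-j}$ with $m=\eps\fa_{k+j}\ge\eps2^{-j}\fa_k$. Use Proposition \ref{prop:barrier} with $T=2^{-k}$ and $M=m$, choosing first $\Lambda$ and then $j$ large.
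\end{proof}

In particular, $D(s,t)>0$ whenever $B_s\ne B_t$ and $s,t\in[0,1]$. The same argument works on every bounded time interval.

\section{Uniqueness of the limit}\label{sec:unique}

\subsection{Counting the intervals used by a shortest path}

Fix a limit $(B,D)$ and times $s\le t$ in $[0,1]$. We assign \emph{pieces} to dyadic intervals, starting with the piece $[s,t]$ of $[0,1]$. If the piece of $I$ lies in one half of $I$, we pass it to that half. Otherwise, we split it at the midpoint of $I$ using \eqref{glue}, and pass the two resulting intervals to the two halves. The dyadic intervals that receive a piece form a tree $\cT$, which we call a \emph{geodesic tree} for $(s,t)$.

The pieces $[u_1,v_1],\dots,[u_{N_k},v_{N_k}]$ at level $k$ satisfy
\begin{equation}\label{chain}
u_1=s,\quad v_{N_k}=t,\quad B_{v_i}=B_{u_{i+1}},\quad\sum_iD(u_i,v_i)=D(s,t).
\end{equation}
If a piece $[u',v']$ descends from a piece $[u,v]$, then \eqref{jump} gives
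\begin{equation}\label{onpath}
D(u,u')+D(u',v)=D(u,v).
\end{equation}
For any subtree $\cT$ containing $[0,1]$, let $\cT_k$ be its set of intervals of level $k$. Put $N_k:=|\cT_k|$ and $\|\cT\|_k:=N_0+\dots+N_k$.

\begin{lem}\label{lem:animal}
Let $Y_I\ge0$ be independent variables indexed by the intervals of level $k$, with $\E e^{Y_I}\le2$. With probability at least $1-2^{-k}$, every subtree satisfies $\sum_{I\in\cT_k}Y_I\le3\|\cT\|_k$.
\end{lem}

\begin{proof}
There are at most $4^m$ subtrees with $m$ vertices. For each of them, the sum exceeds $3m$ with probability at most $2^me^{-3m}$. A subtree that reaches level $k$ has $m>k$. Since $8e^{-3}<1/2$, a union bound completes the proof.
\end{proof}

Fix $L\ge1$. For $I$ of level $k$, let $W_I$ be the largest number of subintervals $J\subset I$ of level $k+L$ whose images $B(J)$ meet a single ball of radius $2^{-(k+L)/2}$.

\begin{lem}\label{lem:W}
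We have $\|W_I\|_\psi\le CL^2$.
\end{lem}

\begin{proof}
Rescale so that the subintervals are $[j,j+1]$ for $0\le j<2^L$. For $z\in\Z^d$, let $W_z$ count those whose images meet $\Ba(z,2)$. Then $W_I\le\max_zW_z$. From any starting point, $\E W_z\le1+C\sum_{1\le j<2^L}j^{-d/2}\le C_1L$. The Markov property at integer times gives
\[
\Pb\big(W_z>i\lceil2C_1L\rceil\big)\le2^{-i}\Pb(W_z\ge1).
\]
Since $\sum_z\Pb(W_z\ge1)\le C2^L$, the lemma follows.
\end{proof}

\begin{prop}\label{prop:count}
There is a constant $C_0$ such that, almost surely, every geodesic tree for every $s\le t$ in $[0,1]$ satisfies
\[
\limsup_{k\to\infty}\fa_k\|\cT\|_k\le C_0D(s,t).
\]
\end{prop}

\begin{proof}
Fix $L$, to be chosen below. Call $I$ of level $k$ \emph{bad} if it contains $u\le v$ with $|B_u-B_v|\ge2^{-(k+L)/2}$ and $D(u,v)<\eta'\fa_k$. By Lemma \ref{lem:uniform}(b), we can choose $\eta'=\eta'(L)$ so that this has probability at most $\exp(-3\cdot2^L)$.

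Suppose that $I\in\cT_k$ is not bad and that its piece satisfies $D(u,v)<\eta'\fa_k$. By \eqref{onpath}, every descendant piece starts within distance $2^{-(k+L)/2}$ of $B_u$. So $I$ has at most $W_I$ descendants in $\cT_{k+L}$. By \eqref{chain}, at most $D(s,t)/(\eta'\fa_k)$ pieces have $D(u,v)\ge\eta'\fa_k$. Hence
\[
N_{k+L}\le\sum_{I\in\cT_k}\big(W_I+2^L1\{I\text{ is bad}\}\big)+\frac{2^LD(s,t)}{\eta'\fa_k}.
\]
By Lemmas \ref{lem:animal} and \ref{lem:W} and the Borel--Cantelli lemma, the sum is at most $CL^2\|\cT\|_k$ for all large $k$, simultaneously for all trees. Since $N_k$ is nondecreasing, $\|\cT\|_{k+L}\le\|\cT\|_k+LN_{k+L}$. Using \eqref{ratio}, we obtain
\[
\fa_{k+L}\|\cT\|_{k+L}\le CL^32^{-\kappa L}\,\fa_k\|\cT\|_k+C(L)D(s,t).
\]
Choose $L$ so that the first coefficient is at most $1/2$, and iterate.
\end{proof}

We will use the following consequence. Let $\mathcal K$ be an infinite set of levels. Suppose that, at each level $k\in\mathcal K$, the variables $Y_I\ge0$ are independent and satisfy $\E e^{\lambda Y_I/\fa_k}\le2$. Lemma \ref{lem:animal} and Proposition \ref{prop:count} show that, almost surely, for all geodesic trees,
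\begin{equation}\label{transfer}
\limsup_{k\in\mathcal K}\sum_{I\in\cT_k}Y_I\le\frac{3C_0}{\lambda}D(s,t).
\end{equation}

\subsection{Optimal constants}

Let $(B,D,D')$ be a system in which $(B,D)$ is a limit and $D'\ge0$ satisfies \eqref{jump}. An almost sure inequality $D'\le CD$ on $[0,1]$ extends to all of $\T$, by stationarity and splitting at the integers.

\begin{prop}\label{prop:rigid}
Suppose that the least deterministic constant $C^*$ with $D'\le C^*D$ almost surely is finite. Then $\Delta:=C^*D-D'$ is a cost. Moreover, for any $\eps,p>0$, only finitely many $k$ have the following property: some $[0,\ell]$ with $\ell\le2^{-k}$ is an $(\eps,\eps\fa_k)$-barrier for $\Delta$ with probability at least $p$.
\end{prop}

\begin{proof}
Splitting at a minimizer in \eqref{glue} for $D$ shows that $\Delta$ is a cost. In the same way, \eqref{chain} and \eqref{onpath} give
\begin{equation}\label{defect}
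\sum_i\Delta(u_i,v_i)\le\Delta(s,t),\qquad\Delta(u,u')\le\Delta(u,v).
\end{equation}

Suppose that infinitely many levels have the stated property. We will choose constants $L,j,H$, in this order. Consider a level $k$ such that $k+j$ has the property, and put $m:=\eps\fa_{k+j}\ge\eps2^{-j}\fa_k$. For $I$ of level $k$, define
\[
Y_I:=\sup_{u\le v\text{ in }I}\big(D(u,v)-H\Delta(u,v)\big)^+\le\Phi(I).
\]
Let $\mathsf G$ be the event that $\Phi(I)\le Hm$ and that $\Delta(u,v)\ge m$ for all $u\le v$ in $I$ with $|B_u-B_v|\ge2^{-(k+L)/2}$. Given $L$, its probability is arbitrarily close to one for large $j$ and $H$, uniformly in $k$. This follows from Proposition \ref{prop:barrier} and Lemma \ref{lem:uniform}(a).

On $\mathsf G$, pairs with $\Delta(u,v)\ge m$ do not contribute to $Y_I$. Suppose that $\Delta(u,v)<m$. By \eqref{defect}, all pieces of a geodesic tree for $(u,v)$ start within distance $2^{-(k+L)/2}$ of $B_u$. There are thus at most $W_I$ pieces at level $k+L$. Hence, on $\mathsf G$,
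\[
Y_I\le W_I\max_J\Phi(J),
\]
where $J\subset I$ ranges over level $k+L$. By Lemmas \ref{lem:uniform} and \ref{lem:W} and \eqref{ratio}, the right-hand side has mean at most $CL^32^{-\kappa L}\fa_k$.

We can therefore make $Y_I/\fa_k$ arbitrarily small in probability, uniformly over the levels considered. It is dominated by $\Phi(I)/\fa_k$, whose exponential moments are all bounded. So we can arrange that $\E e^{6C_0Y_I/\fa_k}\le2$. By \eqref{chain} and \eqref{defect},
\[
D(s,t)\le H\Delta(s,t)+\sum_{I\in\cT_k}Y_I .
\]
Now \eqref{transfer} gives $D\le H\Delta+D/2$. Thus $D'\le(C^*-1/(2H))D$, which contradicts the choice of $C^*$.
\end{proof}

\begin{prop}\label{prop:unique}
Let $(B,D)$ and $(B,D')$ be limits, coupled so that $D$ and $D'$ are conditionally independent given $B$. Then $D=D'$ almost surely.
\end{prop}

\begin{proof}
Given $B$, the restrictions of $D$ to intervals with disjoint interiors are independent. The conditional law of each restriction depends only on the increments of $B$ in its interval, through a rule that is invariant under time shifts. The same holds for $D'$. Hence $(B,D,D')$ is a system. We use primes for quantities defined from $D'$.

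For a geodesic tree of $D$, \eqref{jump} gives $D'(s,t)\le\sum_{I\in\cT_k}\Phi'(I)$. Apply \eqref{transfer} with $Y_I=\Phi'(I)\fa_k/\fa_k'$. We obtain
\[
D'(s,t)\limsup_{k\to\infty}\frac{\fa_k}{\fa'_k}\le CD(s,t).
\]
Since $D'(0,1)>0$, the ratio $\fa_k/\fa'_k$ is bounded above. By symmetry, it is also bounded away from zero. Thus there are optimal deterministic constants $0<c_*\le C^*<\infty$ such that $c_*D\le D'\le C^*D$.

Suppose that $c_*<C^*$. Consider the two costs
\[
\Delta_1:=C^*D-D',\qquad\Delta_2:=c_*^{-1}D'-D,
\]
which satisfy $\Delta_1+c_*\Delta_2=(C^*-c_*)D$. Rescale the triple as in \eqref{rescale}, dividing both distances by $\fa_k$. The constants in the next paragraph do not depend on $k$.

Let $\sigma$ and $\sigma'$ be the times of the minimum and maximum of $B^1$ on $[0,1]$. The interval $[\sigma,\sigma']$ is a bridge with probability $1/2$. By Lemma \ref{lem:uniform}(b), with probability at least $1/3$ it is a bridge with $D(\sigma,\sigma')\ge c$. Hence, for some $i\in\{1,2\}$, with probability at least $1/6$ it is a bridge with $\Delta_i(\sigma,\sigma')\ge c'$. The points $B_\sigma$ and $B_{\sigma'}$ are visited only once during $[0,1]$. Apply Proposition \ref{prop:limit}(a) and (c) to both distances. They give $\delta>0$ such that, with probability at least $1/8$, the interval is a bridge and
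\[
\Delta_i\ge c'/2\quad\text{on }[\sigma,\sigma+\delta]\times[\sigma'-\delta,\sigma'] .
\]

By Lemma \ref{lem:bridge}, at every level $k$, one of the two costs has a barrier as in Proposition \ref{prop:rigid}, with fixed $\eps$ and $p$. The same cost occurs for infinitely many $k$. This contradicts Proposition \ref{prop:rigid}, applied to $(D,D')$ or to $(D',D)$. Hence $D'=C^*D$. Since $\fa(1)=\fa'(1)=1$, we have $C^*=1$.
\end{proof}

\subsection{Proof of the limit theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:unique}, all limits have the same law, so $(B_n,D_n)$ converges. Two conditionally independent copies of $D$ given $B$ are equal, so $D$ is a measurable function of $B$. Proposition \ref{prop:limit}(e) gives convergence at fixed times. All moments of $X_n/a_n$ converge by \eqref{tail}. In particular, $\E X_n/a_n\to\E D(0,1)>0$. Dividing $D$ by this constant gives the normalization in the theorem.

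Property (2) is Proposition \ref{prop:limit}(b). Property (1) follows from \eqref{jump} and the positivity noted after Lemma \ref{lem:uniform}.

The limit $\fa(\lambda)=\lim_n a_{\lambda n}/a_n$ is positive, monotone and multiplicative. Hence $\fa(\lambda)=\lambda^\theta$ for some $\theta$, and $a_n$ is regularly varying with this index. Every rescaling of $(B,D)$ is again a limit, which proves the scaling rule in (3). The proof of Proposition \ref{prop:unique} uses only Proposition \ref{prop:limit}(a)--(d) for the rescaled pairs, \eqref{ratio}, Lemma \ref{lem:uniform} and $\fa(1)=1$. These properties are unchanged when $B$ is rotated. Comparing $D$ with the distance built from the rotated path therefore proves rotation invariance.

Finally, suppose that $D(0,1)$ equals a constant $c>0$ almost surely. Stationarity, scaling and lower semicontinuity then give $D(s,t)\le c(t-s)^\theta$ for all $s\le t$. For any $\delta>0$, the sets $B[0,\delta]$ and $B[1-\delta,1]$ intersect with positive probability. By \eqref{jump}, $c\le2c\delta^\theta$, which is false for small $\delta$. So $D(0,1)$ has positive variance. It is not Gaussian, since it is positive. The last assertion of the theorem follows from convergence of moments.
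\end{proof}

\section{The growth exponent}

In this section, we prove Proposition \ref{prop:main} and Theorem \ref{thm:dim}. We return to the normalization $\fa_k=2^{-k\theta}$.

\begin{proof}[Proof of Proposition \ref{prop:main}]
Regular variation and the variance asymptotics were established in the previous proof. Since $a_n\ge c\sqrt n$, we have $\theta\ge1/2$.

Suppose that $\theta=1/2$. The function $D'(s,t):=|B_t-B_s|$ satisfies \eqref{jump}. Applying \eqref{transfer} with $Y_I=\mathrm{diam}\,B(I)$ gives $D'\le CD$. Let $C^*$ be the optimal constant, and put $\Delta:=C^*D-D'$.

Let $f$ be the piecewise linear path with $f(0)=0$, $f(1/2)=e_1+e_2$ and $f(1)=2e_1$. With positive probability, $\sup_{t\le1}|B_t-f(t)|\le1/100$. On this event, the times $\sigma,\sigma'$ of the minimum and maximum of $B^1$ form a bridge containing $1/2$. Split $D(\sigma,\sigma')$ at $1/2$. The resulting point $B_v=B_u$ is within $1/10$ of $e_1+e_2$. It is therefore not on the segment from $B_\sigma$ to $B_{\sigma'}$, and
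\[
C^*D(\sigma,\sigma')\ge|B_v-B_\sigma|+|B_{\sigma'}-B_u|>|B_{\sigma'}-B_\sigma| .
\]
Thus $\Delta(\sigma,\sigma')>0$. By Proposition \ref{prop:limit}(c) and Lemma \ref{lem:bridge}, $\Delta$ has a barrier with positive probability. By scaling, it has one at every level, with the same constants. This contradicts Proposition \ref{prop:rigid}. Hence $\theta>1/2$.

For the upper bounds, let $\zeta_n$ be the exit time of the walk from $\Ba(0,\sqrt n)$. By convergence of epigraphs and positivity, $X[0,\zeta_n]\ge ca_n$ with probability at least $1/2$ for large $n$. On the other hand, $X[0,\zeta_n]$ is at most the length of the chronological loop-erasure of $S[0,\zeta_n]$. This length has mean $n^{\beta_d/2+o(1)}$, where $\beta_2=5/4$ \cite{Ke,Ma} and $\beta_3\le5/3$ \cite{La99,Sh18}. Therefore $\theta_d\le\beta_d/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dim}]
By Kaufman's theorem \cite[Theorem 9.28]{MP}, almost surely $\dim_HB(Z)=2\dim_HZ$ simultaneously for all $Z\subset[0,1]$. By Lemma \ref{lem:uniform}(a), $\|\omega(2^{-k},1)\|_\psi\le C(k+1)2^{-k\theta}$. Hence, almost surely, for each $\theta'<\theta$ there is a finite $C$ such that $D(u,v)\le C(v-u)^{\theta'}$ on $[0,1]$.

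Let $Z$ be chronological, and let $s<t$ be points of $Z$ with $B_s\ne B_t$. Suppose that $\dim_HZ<\theta'<\theta$. By compactness, $Z\cap[s,t]$ can be covered by finitely many disjoint intervals $[u_i,v_i]\subset[s,t]$, with endpoints in $Z$, such that $\sum_i(v_i-u_i)^{\theta'}$ is arbitrarily small. Consecutive intervals are separated by components of $\mathbb R\setminus Z$, so $B_{v_i}=B_{u_{i+1}}$. Now \eqref{jump} gives $D(s,t)=0$, a contradiction. Thus $\dim_HB(Z)\ge2\theta$.

For equality, take a geodesic tree for $(0,1)$. Let $Z$ be the intersection, over all levels, of the union of the pieces at that level. Endpoints of pieces persist at all later levels, so \eqref{chain} shows that $Z$ is chronological and contains $0$ and $1$. By Proposition \ref{prop:count}, it is covered by $O(2^{k\theta})$ intervals of length $2^{-k}$. Hence $\dim_HB(Z)\le2\theta$.
\end{proof}

\begin{thebibliography}{99}

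\bibitem{AO} A.~Adhikari and I.~Okada. Phase transition on the fluctuation of the structure of random walk ranges. arXiv:2602.07304.

\bibitem{AOS} A.~Adhikari, I.~Okada and D.~Shiraishi. Graph distance and effective resistance of the random walk trace in four and five dimensions. arXiv:2608.23135.

\bibitem{BH} J.~B\"aumler and T.~Hutchcroft. On self-similar random quotients of the line. arXiv:2610.39953.

\bibitem{BL} K.~Burdzy and G.~F.~Lawler. Rigorous exponent inequalities for random walks. \emph{J. Phys. A} 23 (1990), L23--L28.

\bibitem{CGGK} J.~T.~Cox, A.~Gandolfi, P.~S.~Griffin and H.~Kesten. Greedy lattice animals I: upper bounds. \emph{Ann. Appl. Probab.} 3 (1993), 1151--1169.

\bibitem{Cr} D.~A.~Croydon. Random walk on the range of random walk. \emph{J. Stat. Phys.} 136 (2009), 349--372.

\bibitem{DFH} J.~Ding, Z.~Fan and L.-J.~Huang. Uniqueness of the critical long-range percolation metrics. arXiv:2308.00621.

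\bibitem{DW} J.~Ding and M.~Wirth. Percolation for level-sets of Gaussian free fields on metric graphs. \emph{Ann. Probab.} 48 (2020), 1411--1435.

\bibitem{GM} E.~Gwynne and J.~Miller. Existence and uniqueness of the Liouville quantum gravity metric for $\gamma\in(0,2)$. \emph{Invent. Math.} 223 (2021), 213--333.

\bibitem{HW} J.~M.~Hammersley and D.~J.~A.~Welsh. Further results on the rate of convergence to the connective constant of the hypercubical lattice. \emph{Quart. J. Math.} 13 (1962), 108--110.

\bibitem{Ke} R.~Kenyon. The asymptotic determinant of the discrete Laplacian. \emph{Acta Math.} 185 (2000), 239--286.

\bibitem{La91} G.~F.~Lawler. \emph{Intersections of Random Walks}. Birkh\"auser, 1991.

\bibitem{La96} G.~F.~Lawler. Cut times for simple random walk. \emph{Electron. J. Probab.} 1 (1996), no.~13.

\bibitem{La99} G.~F.~Lawler. Loop-erased random walk. In \emph{Perplexing Problems in Probability}, Birkh\"auser, 1999, 197--217.

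\bibitem{La05} G.~F.~Lawler. \emph{Conformally Invariant Processes in the Plane}. Amer. Math. Soc., 2005.

\bibitem{Ma} R.~Masson. The growth exponent for planar loop-erased random walk. \emph{Electron. J. Probab.} 14 (2009), 1012--1073.

\bibitem{MP} P.~M\"orters and Y.~Peres. \emph{Brownian Motion}. Cambridge University Press, 2010.

\bibitem{RW} R.~T.~Rockafellar and R.~J.-B.~Wets. \emph{Variational Analysis}. Springer, 1998.

\bibitem{SLD} Q.~Shi, X.~Li and Y.~Deng. Fractal dimensions of paths on three-dimensional random-walk traces. arXiv:2610.39612.

\bibitem{Sh18} D.~Shiraishi. Growth exponent for loop-erased random walk in three dimensions. \emph{Ann. Probab.} 46 (2018), 687--774.

\bibitem{Sh26} D.~Shiraishi. Graph distance and percolation dimension of three-dimensional Brownian motion. arXiv:2610.32137.

\bibitem{SW} D.~Shiraishi and S.~Watanabe. Graph distance and effective resistance of the four-dimensional random walk trace. arXiv:2602.17076.

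\bibitem{Zh} D.~Zhan. Loop-erasure of plane Brownian motion. \emph{Comm. Math. Phys.} 303 (2011), 709--720.

\bibitem{ZDH} J.~Zhou, Z.~Deng and P.~Hou. Fractals of simple random walks in two dimensions: a Monte Carlo study. arXiv:2604.21341.

\end{thebibliography}

\end{document}
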